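\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}

\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[de]{Theorem}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{pro}[de]{Proposition}
\newtheorem{cor}[de]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[de]{Example}
\numberwithin{equation}{section}

\title[The quotient $G/G^p$ and the modular group algebra]{The modular group algebra determines $G/G^p$ for odd $p$}
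\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We prove that the group algebra $\F G$ of an arbitrary finite $p$-group $G$ determines $G/G^p$, the largest quotient of $G$ of exponent $p$. Previously, this quotient was known to be determined only modulo the $p$th term of its lower central series. The ideal that defines $\F[G/G^p]$ is not preserved by automorphisms of $\F G$, and we recover the quotient from gradings instead.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The modular isomorphism problem}

Let $G$ and $H$ be finite $p$-groups whose group algebras $\F G$ and $\F H$ are isomorphic. The modular isomorphism problem asks whether $G$ and $H$ must be isomorphic. Garc\'ia-Lucas, Margolis and del R\'io found counterexamples for $p=2$ \cite{GMR22}. For odd $p$ the problem is open; see \cite{Ma22} for its history.

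A basic part of the problem is to decide which natural quotients of $G$ are determined by $\F G$, with no hypothesis on $G$. Write $\gamma_i(G)$ for the lower central series, $G'$ for the commutator subgroup, $G^p$ for the subgroup generated by $p$th powers, and $D_i(G)$ for the Jennings series. Passi and Sehgal showed that $G/D_3(G)$ is determined \cite{PS72}, and Sandling did the same for $G/(G')^p\gamma_3(G)$ \cite{Sa89}. For odd $p$, Hertweck obtained $G/D_4(G)$ \cite{He07}.

The closest result to ours is due to Tuzzolo \cite{Tu26}. He proved for odd $p$ that $\F G$ determines
\[
G/D_p(G)=G/G^p\gamma_p(G).
\]
His argument uses the logarithm and the Lazard correspondence, which account for the factor $\gamma_p(G)$. For a fixed prime, all of these quotients have bounded nilpotency class.

\subsection{The largest quotient of exponent $p$}

In this article we remove the bound on the class. Theorem \ref{thm:main} says that, for odd $p$, an isomorphism $\F G\cong\F H$ implies
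\[
G/G^p\cong H/H^p.
\]
Every finite group of exponent $p$ occurs as such a quotient. The result does not reduce to the case in which $G$ itself has exponent $p$, because the given isomorphism need not descend to the group algebras of the quotients (Example \ref{ex:ideal}).

The proof has two parts. A normal subgroup $N$ of $G$ grades the group algebra by $G/N$. In the first part we make the isomorphism respect this grading, modulo a small ideal, for smaller and smaller $N$. Each step moves a torus of derivations by a unipotent group of automorphisms. Along the way we discard certain subgroups of $p$th powers. A counting argument shows that the process can stop only when $N/N^p$ has class at most two.

The first part requires an extension of $\F$ whose degree is a power of $p$. In the second part we return to the prime field. The Cartier operator shows that our map is already rational on the commutator subgroup of $N/N^p$. A Cayley transform and Lang's theorem then complete the descent.

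Several of the tools have earlier sources. The relation between gradings and tori of derivations is studied in \cite{BR21}, and integrable derivations of group algebras in \cite{FGM02}. Truncated exponentials were used to move tori by Winter \cite{Wi69}. Our descent is a relative of the descent of forms along extensions of odd degree \cite{BL90}.

We do not settle the full isomorphism problem for odd $p$, since our argument loses the structure of $G^p$. We make no claim for $p=2$.

\section{Groups, group algebras and rational points}

\subsection{Notation}

Throughout, $p$ is odd, and $G$, $H$, $N$ and $\tN$ are finite $p$-groups. Most of the argument takes place over the perfect field
\[
k=\bigcup_{s\geq 0}\mathbb{F}_{p^{p^s}}\subset\Fb .
\]
We write $Z(N)$ and $Z_2(N)$ for the center and second center, and $\Phi(N)=N'N^p$ for the Frattini subgroup. Let $\Omega(N)$ be the group of \emph{central} elements of order dividing $p$, and let $B(N)$ be the preimage in $N$ of $\Omega(N/\Omega(N))$. Commutators in $B(N)$ lie in $\Omega(N)$, so $x\mapsto x^p$ is a homomorphism $B(N)\to\Omega(N)$.

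Our commutators are $[x,y]=xyx^{-1}y^{-1}$. Since $p$ divides $\binom p2$,
\begin{equation}\label{eq:power}
[x^p,y]=[x,y]^p\qquad\text{whenever }[x,[x,y]]\in\Omega(N).
\end{equation}

The augmentation ideal $I(N)$ is the radical of $kN$. The ideal $J(N)=I(N')kN$ is generated by the elements $xy-yx$. Thus it lies in $I(N)^2$, and it is preserved by isomorphisms and derivations. We use the same notation over other fields of characteristic $p$.

We need the first terms of Jennings' description of the radical series \cite{Je41}. The space $I(N)/I(N)^2$ is $N/\Phi(N)\otimes k$. If $d$ is its dimension, then
\begin{equation}\label{eq:jennings}
\dim I(N)^2/I(N)^3=\binom{d+1}{2}+\dim_{\F}N'N^p/\gamma_3(N)N^p .
\end{equation}

\begin{ex}\label{ex:ideal}
Let $G$ be the group of order $p^5$ generated by $x$ and $y$ of order $p^2$, with $w=[x,y]$ central of order $p$. Put $u(y)=1+(y-1)^2$. Then
\[
(xu(y))^p=x^p\prod_{i=0}^{p-1}u(w^iy),
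\]
and the $p$th power of this element is $1$. Hence $x\mapsto xu(y)$, $y\mapsto y$ defines an automorphism of $\F G$. In $\F[G/G^p]$, the displayed element becomes
$1+(w-1)^{p-1}D^{p-2}(Du/u)$, where $D=y\,d/dy$. This is not $1$, because $Du/u$ is not constant. So the kernel of $\F G\to\F[G/G^p]$ is not preserved.
\end{ex}

\subsection{$p$-central groups}

\begin{de}
The group $N$ is \emph{$p$-central} if every element of order $p$ is central.
\end{de}

The next two lemmas belong to the standard theory of these groups; compare \cite{Bu70} and \cite{GW11}. We include the short proofs.

\begin{lemma}\label{lem:central}
Suppose that every element of order $p$ in $Z_2(N)$ is central. Then $N$ and $N/\Omega(N)$ are $p$-central, and $x\mapsto x^p$ embeds $B(N)/\Omega(N)$ in $\Omega(N)$.
\end{lemma}

\begin{proof}
Write $\Omega=\Omega(N)$. The last assertion holds because $B(N)\leq Z_2(N)$.

Let $x\Omega$ be an element of order $p$ in $Z_2(N/\Omega)$, and let $c=[x,y]$ with $y\in N$. Then $[c,N]\leq\Omega$, so $c\in Z_2(N)$ and $c^p=[x^p,y]=1$ by \eqref{eq:power}. Therefore $c\in\Omega$, and $x\Omega$ is central. Thus $N/\Omega$ inherits the hypothesis, and it is $p$-central by induction on the order. An element of order $p$ in $N$ now lies in $B(N)$, so it is central.
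\end{proof}

\begin{lemma}\label{lem:count}
Let $N$ be $p$-central.
\begin{enumerate}
\item We have $|N:N^p|\leq|\Omega(N)|$.
\item Each noncentral $g\in N$ is conjugate to $wg$ for some $w\neq1$ in $\Omega(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\Omega_0=1$ and $\Omega_{i+1}/\Omega_i=\Omega(N/\Omega_i)$. By Lemma \ref{lem:central}, the $p$th power map embeds $\Omega_{i+1}/\Omega_i$ in $\Omega_i/\Omega_{i-1}$ for $i\geq1$. Hence
$|N^p\cap\Omega_i:N^p\cap\Omega_{i-1}|\geq|\Omega_{i+1}:\Omega_i|$. Multiplying these inequalities gives (1).

For (2), choose $y$ and $i$ such that $1\neq[y,g]\in\Omega_i$, with $i$ as small as possible. If $i\geq2$, then \eqref{eq:power} gives $[y^p,g]\equiv[y,g]^p$ modulo $\Omega_{i-2}$. So $[y^p,g]$ is a nontrivial element of $\Omega_{i-1}$, contrary to the choice of $i$. Thus $i=1$, and we take $w=[y,g]$.
\end{proof}

\begin{lemma}\label{lem:centers}
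Let $\psi:k\tN\to kN$ be an isomorphism, where $N$ is $p$-central. Put $Z=Z(N)$ and $\tZ=Z(\tN)$. Then
\[
\psi(k[\tZ^p])=k[Z^p]\qquad\text{and}\qquad\psi(I(\tZ)k\tN)=I(Z)kN .
\]
\end{lemma}

\begin{proof}
The center of $kN$ is $kZ\oplus\fc$, where $\fc$ is spanned by the noncentral class sums. The space $\fc$ is the intersection of the center with the span of all $xy-yx$. Hence $\psi$ matches it with the corresponding space for $\tN$, and $|\tZ|=|Z|$.

By Lemma \ref{lem:count}(2), each noncentral class sum of $N$ is a multiple of
$1+w+\cdots+w^{p-1}=(w-1)^{p-1}$ for some $w\in\Omega(N)$. So every element of $\fc$ has $p$th power zero. Taking $p$th powers of the two centers gives the first equality. We also have $\fc\subseteq I(Z)kN$, so $\psi(I(\tZ))\subseteq I(Z)kN$. The second equality follows by comparing dimensions.
\end{proof}

\subsection{Rational points}

Algebraic groups and varieties are taken with their reduced structure. By a \emph{torsor} we mean a nonempty variety with an action that is simply transitive on $\Fb$-points.

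\begin{lemma}\label{lem:torsor}
Let $\mathcal X$ be a torsor under a linear algebraic group $\mathcal A$, both defined over a finite subfield $F$ of $k$.
\begin{enumerate}
\item If $\pi_0(\mathcal A)$ is a $p$-group, then $\mathcal X$ has a $k$-point.
\item If $\pi_0(\mathcal A)$ has order prime to $p$ and $\mathcal X$ has a $k$-point, then $\mathcal X$ has an $F$-point.
\end{enumerate}
\end{lemma}

\begin{proof}
The Galois group of $F$ acts on $\pi_0(\mathcal A)$ and $\pi_0(\mathcal X)$ through a finite cyclic group $\Gamma_p\times\Gamma'$, where $\Gamma_p$ is a $p$-group and $\Gamma'$ has order prime to $p$. By Lang's theorem \cite{La56}, a component of $\mathcal X$ that is defined over a finite field has a point over that field.

In case (1), $\Gamma'$ fixes a component. This is Glauberman's lemma \cite{Gl64}: a solvable group acting compatibly on a group of coprime order and on a transitive set for that group has a fixed point in the set. The fixed component is defined over a finite subfield of $k$.

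In case (2), the set of components fixed by $\Gamma'$ is nonempty, and $\pi_0(\mathcal A)^{\Gamma'}$ acts simply transitively on it. Its size is therefore prime to $p$, so $\Gamma_p$ fixes one of its members.
\end{proof}

\section{Derivations and gradings}

In this section we fix $N$, and write
\[
\Omega=\Omega(N),\qquad B=B(N),\qquad J=J(N),\qquad\fq=I(\Omega)^2kN.
\]
Each $g\in N$ gives a linear map $\kappa_g:B/\Omega\to\Omega$, $x\mapsto[x,g]$. The assignment $g\mapsto\kappa_g$ is a homomorphism.

\begin{de}\label{de:admissible}
A noncentral element $b\in B$ is \emph{admissible} if at least one of the following holds:
\begin{enumerate}
\item $b^p=1$;
\item $\kappa_g$ has rank at least two for every $g$ that does not commute with $b$.
\end{enumerate}
\end{de}

Fix an admissible element $b$, and put $M=C_N(b)$. This is the kernel of $g\mapsto[b,g]$, so $N/M$ is elementary abelian and nontrivial. Note that $M$ contains $\Omega$ and $b$.

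\subsection{Integrating derivations}

Derivations $E$ of $\F N$ correspond to $1$-cocycles $f:N\to\F N$ for the conjugation action, by the formula $E(y)=f(y)y$. Inner derivations correspond to coboundaries. The module $\F N$ is the direct sum of the modules $\F X$, where $X$ runs over the conjugacy classes.

\begin{lemma}\label{lem:flow}
Let $X$ be a conjugacy class outside $M$. Every element of $H^1(N;\F X)$ has a representative whose derivation $E$ has the following property. For all $t\in\Fb$, the map
\[
\eta_t=1+tE+\tfrac12t^2E^2
\]
is an automorphism of $\Fb N$. It is the identity modulo $J$, and its restriction to $\Fb M$ is the identity modulo $\fq$.
\end{lemma}

\begin{proof}
Choose $g\in X$, and let $C=C_N(g)$. Put $b_1=b$. In case (1) of Definition \ref{de:admissible}, let $r=1$. Otherwise let $r=2$, and choose $b_2\in B$ so that $[b_1,g]$ and $[b_2,g]$ are independent. The elements $[b_i,g]$ generate a subgroup $S\leq\Omega\cap N'$ of rank $r$. Let $K$ be the subgroup of all $y$ with $[y,g]\in S$. Then $y\mapsto[y,g]$ identifies $K/C$ with $S$.

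The module $\F X$ is induced from the $K$-module $\F S\cdot g$, which we regard as the space of functions on $K/C\cong\F^r$. A polynomial function of degree at most $m$ is killed by $I(S)^{m+1}$. It therefore lies in $I(S)^{r(p-1)-m}g$.

By Shapiro's lemma,
\[
H^1(N;\F X)\cong H^1(K;\F S\cdot g)\cong\Hom(C,\F).
\]
Given $\lambda\in\Hom(C,\F)$, extend it to a function on $K$ by
$\lambda(b_1^ib_2^jc)=\lambda(c)$ for $0\leq i,j<p$ and $c\in C$. Here $b_2$ is omitted if $r=1$. Then
\[
f(y)(xC)=\lambda(x)-\lambda(y^{-1}x)
\]
is a cocycle on $K$ that represents $\lambda$. We evaluate it on generators of $K$, at $x=b_1^ib_2^j$. For $c\in C$, we find
\begin{align*}
-f(c^{-1})&=\lambda(c)+i\lambda([c,b_1])+j\lambda([c,b_2]),\\
-f(b_1^{-1})&=\delta_{i,p-1}\,\lambda(b_1^p),\\
-f(b_2^{-1})&=\delta_{j,p-1}\,\lambda(b_2^p)+i\lambda([b_2,b_1]).
\end{align*}
If $r=2$, these functions have degree at most $p-1$. Hence $f$ takes values in the submodule $I(S)^{p-1}g$. If $r=1$, then $f(b^{-1})=0$, and $f(c^{-1})$ has degree at most one. It is constant when $c\in M$. Hence $f$ takes values in $I(S)^{p-2}g$, and its values on $K\cap M=\langle b\rangle(C\cap M)$ lie in $I(S)^{p-1}g$.

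The corresponding cocycle on $N$ is
\[
y\longmapsto\sum_{\tau}\tau'f(\tau'^{-1}y\tau)\tau'^{-1},
\]
where $\tau$ runs over a transversal for $N/K$, and $\tau'$ represents $y\tau K$. Choose the transversal to consist of products $\tau_1\tau_2$, where $\tau_1$ represents a coset in $N/KM$ and $\tau_2\in M$ represents a coset in $KM/K$. Then $\tau'^{-1}y\tau\in K\cap M$ whenever $y\in M$.

Put $\fs=I(S)\F N$. Let $e=p-2$ if $r=1$, and let $e=p-1$ if $r=2$. We have obtained a derivation with
\[
E(\F N)\subseteq\fs^e,\qquad E(\F M)\subseteq\fs^{p-1}.
\]
Since $S\leq M$, the Leibniz rule gives $E^2(\F N)\subseteq\fs^{e+p-2}$. In both cases $2e+p-2>r(p-1)$, because $p\geq3$. So $\fs^{2e+p-2}=0$, and all products $E(x)E^2(y)$, $E^2(x)E(y)$ and $E^2(x)E^2(y)$ vanish. This shows that $\eta_t$ is multiplicative.

The two congruences follow from $\fs\subseteq J$ and $\fs^2\subseteq\fq$. The first one makes $\eta_t$ the identity on $I(N)/I(N)^2$, so $\eta_t$ is bijective.
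\end{proof}

\subsection{Conjugacy of gradings}

We can now move an arbitrary group basis until it is homogeneous for the $N/M$-grading.

\begin{pro}\label{pro:grading}
Let $\psi:k\tN\to kN$ be an isomorphism. There are a normal subgroup $\tM$ of $\tN$, an isomorphism $\psi_1:k\tN\to kN$, and a unit $a\in kN$ such that:
\begin{enumerate}
\item $\psi_1$ is graded with respect to some isomorphism $\tN/\tM\cong N/M$;
\item $\psi_1\equiv\psi$ modulo $J$;
\item $\psi(x)\equiv a\psi_1(x)a^{-1}$ modulo $\fq$ for all $x\in k\tM$.
\end{enumerate}
\end{pro}

\begin{proof}
Use $\psi$ to regard $\tN$ as a basis of $FN$, for some finite subfield $F$ of $k$. Choose a basis $\chi_1,\dots,\chi_s$ of $\Hom(N/M,\F)$, and define derivations by $D_i(y)=\chi_i(y)y$ for $y\in N$. They commute and satisfy $D_i^p=D_i$. Their joint eigenspaces form the $N/M$-grading.

The operators $\ad D_i$ decompose the space of derivations into weight spaces, with weights $\alpha\in\F^s$. Let $\fk$ be the Lie ideal of derivations with image in $J$. A derivation of nonzero weight corresponds to a cocycle whose values are supported outside $M$. It is therefore a linear combination of inner derivations and the derivations of Lemma \ref{lem:flow}. In particular, it lies in $\fk$. Let $n$ be the total dimension of the nonzero weight spaces.

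Let $\mathcal T$ be the variety of tuples $(X_1,\dots,X_s)$ of derivations such that
\[
X_i-D_i\in\fk,\qquad X_i^p=X_i,\qquad[X_i,X_j]=0.
\]

We first construct a point of $\mathcal T(F)$ from $\tN$. Each $\chi\in\Hom(\tN,\F)$ gives a derivation $\widetilde D_\chi(h)=\chi(h)h$. The bracket $[D_i,\widetilde D_\chi]$ has no component of weight zero, so it lies in $\fk$. Thus $D_i$ commutes with every $\widetilde D_\chi$ on the commutative algebra $FN/J=FW$, where $W=\tN/\tN'$. For $h\in W$, it follows that $D_i(h)=f_hh$ with $f_h\in F[W^p]$. Derivations of $FW$ vanish on $F[W^p]$, so $D_i^p=D_i$ gives $f_h^p=f_h$. As $FW$ is local, $f_h\in\F$. Therefore $h\mapsto f_h$ is a character $\widetilde\chi_i$, and
$\widetilde D=(\widetilde D_{\widetilde\chi_1},\dots,\widetilde D_{\widetilde\chi_s})$
belongs to $\mathcal T(F)$.

Next we show that $|\mathcal T(F)|\leq|F|^n$. For each $\alpha\neq0$, fix an index $i(\alpha)$ with $\alpha_{i(\alpha)}\neq0$. It suffices to prove that a point $X$ of $\mathcal T$ is determined by the weight components $(X_{i(\alpha)})_\alpha$.

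Elements of $\fk$ raise the radical filtration, so they generate a nilpotent associative algebra of operators. Let $\fk_m$ be the intersection of $\fk$ with the $m$th power of that algebra. These spaces are stable under each $\ad D_i$. Moreover, $\fk_{m+1}$ contains $[\fk,\fk_m]$ and the $p$th powers of elements of $\fk_m$.

Suppose that $X$ and $X'$ have the same chosen components, and that all differences $Y_i=X_i-X_i'$ lie in $\fk_m$. Subtract the equations for $X$ and $X'$, using Jacobson's formula for the $p$th power of a sum. This gives
\[
Y_i\equiv(\ad D_i)^{p-1}Y_i,\qquad[D_i,Y_j]\equiv[D_j,Y_i]\pmod{\fk_{m+1}}.
\]
By the first congruence, the weight zero component of $Y_i$ lies in $\fk_{m+1}$. By the second, with $i=i(\alpha)$, so does $(Y_j)_\alpha$ for every $\alpha\neq0$. Induction on $m$ yields $X=X'$.

Now let $\mathcal U_0$ be the algebraic group of automorphisms of $\Fb N$ that are the identity modulo $J$, and that restrict to the identity modulo $\fq$ on $\Fb M$. These automorphisms preserve $\fq$, since $\Omega\leq M$, and so they do form a group. Let $\mathcal U$ be the product of its identity component with the group of inner automorphisms. Then $\mathcal U$ is connected and defined over $\F$. It is unipotent, because it acts trivially on $I(N)/I(N)^2$. It acts on $\mathcal T$ by conjugation.

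Let $\mathcal O$ be the orbit of $D=(D_1,\dots,D_s)$. By Lemma \ref{lem:flow}, the Lie algebra of $\mathcal U$ contains every derivation of nonzero weight. The map $E\mapsto([E,D_i])_i$ is injective on their span, so $\dim\mathcal O\geq n$. A homogeneous space of a connected unipotent group over a perfect field is an affine space \cite[Theorem 5]{Ro63}. Hence $|\mathcal O(F)|\geq|F|^n$. We conclude that $\mathcal O(F)=\mathcal T(F)$, so $\widetilde D\in\mathcal O$.

The elements of $\mathcal U$ that carry $D$ to $\widetilde D$ form a torsor under the stabilizer of $D$. This stabilizer is unipotent, so its component group is a $p$-group. Lemma \ref{lem:torsor}(1) provides $\eta\in\mathcal U(k)$ with $\eta D\eta^{-1}=\widetilde D$.

Set $\tM=\bigcap_i\ker\widetilde\chi_i$ and $\psi_1=\eta^{-1}\psi$. Then (1) and (2) hold. By the definition of $\mathcal U$, there is an element $a$ of augmentation $1$ such that $\eta(x)a\equiv ax$ modulo $\fq$ for all $x\in M$. These are linear equations over $k$, so we may choose $a$ in $kN$. This gives (3).
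\end{proof}

\section{Partial isomorphisms}

When $N$ is normal in $G$, the automorphism $\eta$ above need not extend to $kG$. We therefore keep an exact isomorphism on $kN$, and retain the rest of the structure only modulo $I(\Omega(N))^2$.

\begin{de}
A \emph{partial isomorphism} from $H$ to $G$, with kernels $\tN\trianglelefteq H$ and $N\trianglelefteq G$, consists of:
\begin{enumerate}
\item an identification of $H/\tN$ with $Q=G/N$;
\item an algebra isomorphism $\psi:k\tN\to kN$;
\item a homomorphism of $Q$-graded algebras
\[
\varphi:kH\longrightarrow kG/I(\Omega(N))^2kG
\]
whose restriction to $k\tN$ is induced by $\psi$.
\end{enumerate}
\end{de}

An isomorphism $\F H\cong\F G$ gives a partial isomorphism with kernels $H$ and $G$. We have two ways to make the kernels smaller.

\begin{pro}\label{pro:shrink}
Suppose that a partial isomorphism from $H$ to $G$ has kernels $\tN$ and $N$. Let $b\in N$ be admissible, and assume that $M=C_N(b)$ is normal in $G$. Then there is a partial isomorphism from $H$ to $G$ whose kernel in $G$ is $M$.
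\end{pro}

\begin{proof}
Write $\Omega=\Omega(N)$ and $\Lambda=kG/I(\Omega)^2kG$. The algebra $\Lambda$ is graded by $G/M$. Take $\tM$, $\psi_1$ and $a$ from Proposition \ref{pro:grading}. After conjugating $\psi$ and $\varphi$ by $a^{-1}$, we may assume that $a=1$. Then $\varphi$ agrees with $\psi_1$ on $k\tM$, and $\varphi(k\tM)$ is the image of $kM$ in $\Lambda$.

For $h\in H$, write $\varphi(h)=ug$, where $g\in G$ and $u$ is a unit of $kN/\fq$. Conjugation by $u$ is trivial on $I(N)/I(N)^2$. Hence the isomorphism
\[
\tN/\Phi(\tN)\otimes k\longrightarrow N/\Phi(N)\otimes k
\]
induced by $\psi$ carries the action of $h$ to that of $g$. It is also induced by $\psi_1$, so it matches the subspaces defined by $\tM$ and $M$. Therefore $\tM$ is normal in $H$.

It follows that $\varphi(h)$ normalizes the image of $kM$, and so does $u$. Decompose $u=\sum_tu_t$ into homogeneous components, with $t\in N/M$. Some component $u_{t_0}$ has nonzero augmentation, and is thus a unit. An equation $ux=x'u$ with $x,x'\in kM$ implies $u_{t_0}x=x'u_{t_0}$. So $v=u_{t_0}^{-1}u$ centralizes the image of $kM$. In particular $v$ commutes with $b$, which means that
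\[
([b,t]-1)v_t=0\quad\text{in }kN/\fq .
\]
For $t\neq1$, the element $[b,t]-1$ is nonzero in $I(\Omega)/I(\Omega)^2$. Since $kN$ is free over $k\Omega$, we get $v_t\in I(\Omega)\Lambda$. Thus $\varphi(h)$ is homogeneous for $G/M$ modulo the square-zero ideal $I(\Omega)\Lambda$.

Its degree defines a homomorphism $H\to G/M$ that lifts $H\to Q$. On $\tN$, this degree can be read in $k[N/M]$, where $\psi$ and $\psi_1$ agree. Hence it induces an isomorphism $H/\tM\cong G/M$.

Let $\varphi_1(h)$ be the component of $\varphi(h)$ in this degree. The other components lie in $I(\Omega)\Lambda$, so a product of two of them is zero. Consequently $\varphi_1(hh')=\varphi_1(h)\varphi_1(h')$. The linear extension of $\varphi_1$ and the restriction of $\psi_1$ to $k\tM$ give the required partial isomorphism, because $\Omega\leq\Omega(M)$.
\end{proof}

\begin{lemma}\label{lem:quotient}
Suppose that a partial isomorphism from $H$ to $G$ has kernels $\tN$ and $N$, and that $N$ is $p$-central. Then it induces a partial isomorphism from $H/Z(\tN)^p$ to $G/Z(N)^p$, with kernels $\tN/Z(\tN)^p$ and $N/Z(N)^p$.
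\end{lemma}

\begin{proof}
By Lemma \ref{lem:centers}, $\psi$ descends to an isomorphism between the group algebras of the new kernels. The image of $\Omega(N)$ lies in $\Omega(N/Z(N)^p)$, and $\varphi$ is induced by $\psi$ on $\tN$. So $\varphi$ descends as well.
\end{proof}

\begin{pro}\label{pro:terminal}
Suppose that $\F G\cong\F H$. After dividing $G$ and $H$ by suitable normal subgroups contained in $G^p$ and $H^p$, there is a partial isomorphism whose kernels satisfy
\[
\gamma_3(N)\leq(N')^p\qquad\text{and}\qquad\gamma_3(\tN)\leq(\tN')^p .
\]
\end{pro}

\begin{proof}
Among all partial isomorphisms between such quotients, choose one with $|N|$ minimal. Write $\Omega=\Omega(N)$ and $A=B(N)/\Omega$. If $b\Omega\in A$ is fixed by $G$, then $C_N(b)$ is normal in $G$. So Proposition \ref{pro:shrink} shows that no $G$-fixed element of $A$ is represented by an admissible element.

Suppose that $N$ is not $p$-central. By Lemma \ref{lem:central}, there is a noncentral element of order $p$ in $Z_2(N)$. It belongs to $B(N)$, so the $p$th power map $A\to\Omega$ has nonzero kernel. This kernel contains a nonzero $G$-fixed element. Any representative is noncentral of order $p$, hence admissible. This contradiction shows that $N$ is $p$-central. Lemma \ref{lem:quotient} and minimality now give $Z(N)=\Omega$.

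Let $U\subseteq\Hom(A,\Omega)$ be the space of all $\kappa_g$ with $g\in N$. Let $A_0\subseteq A$ be the subspace killed by all members of $U$ of rank one. It is stable under $G$. Any representative of a nonzero element of $A_0$ is noncentral and satisfies Definition \ref{de:admissible}(2). Hence $A_0=0$.

We can therefore choose $\dim A$ members of $U$ of rank one whose kernels intersect in zero. They are linearly independent, so $|A|\leq|U|$. Apply Lemma \ref{lem:count}(1) to the $p$-central group $N/\Omega$. We obtain
\[
|N:N^p\Omega|\leq|A|\leq|U|.
\]
But $U$ is an abelian quotient of $N/N^p\Omega$. Thus $N'\leq N^pZ(N)$.

By \eqref{eq:jennings}, the condition $N'\leq N^pZ(N)$ depends only on the algebra $k[N/Z(N)]$. Lemma \ref{lem:centers} then gives $\tN'\leq\tN^pZ(\tN)$.

Finally, \eqref{eq:power} shows that $p$th powers are central in $N/(N')^p\gamma_4(N)$. So the image of $N'$ is central there, and $\gamma_3(N)\leq(N')^p\gamma_4(N)$. As $N$ is nilpotent, $\gamma_3(N)\leq(N')^p$. The same argument applies to $\tN$.
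\end{proof}

\section{Descent to the prime field}

In this section we fix a partial isomorphism as in Proposition \ref{pro:terminal}.

\subsection{A quotient of the group algebra}

The group $N/N^p$ has exponent $p$ and class at most two. By Baer's correspondence \cite{Ba38}, it is a Lie algebra $L$ over $\F$, with group law
\[
x*y=x+y+\tfrac12[x,y].
\]
Let $C=[L,L]$. Define $\widetilde L$ and $\tC$ from $\tN$ in the same way. For a field $K$ of characteristic $p$, write $L_K=L\otimes K$ and $C_K=C\otimes K$.

The following construction is a form of the recovery of $N/D_3(N)$ in \cite{PS72}.

\begin{de}
Let $\fa\subset KN$ be the ideal spanned by $I(N)^3$ and the squares of elements of $I(N)$. Put $R_K(G)=KG/\fa KG$. This algebra is graded by $Q$. Let $G_K$ be its group of homogeneous units of augmentation $1$. Define $R_K(H)$ and $H_K$ similarly, using $\tN$.
\end{de}

\begin{lemma}\label{lem:baer}
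The map $x\mapsto x-1$ identifies $L_K$ with $I(N)/\fa$, and the product on $I(N)/\fa$ becomes $\frac12[x,y]$. Hence $G_K$ is an extension of $Q$ by $(L_K,*)$, and $G_{\F}=G/N^p$.
\end{lemma}

\begin{proof}
Since $p\geq3$, the subgroup $N^p$ maps to $1$. Elements of $I(N)$ anticommute modulo $\fa$, so
\[
xy-1\equiv(x-1)+(y-1)+\tfrac12([x,y]-1)\pmod{\fa}.
\]
This gives a linear surjection $L_K\to I(N)/\fa$, together with the formula for the product. The squares span a subspace of $I(N)^2/I(N)^3$ of dimension at most $\binom{d+1}2$. By \eqref{eq:jennings}, the surjection is an isomorphism.
\end{proof}

The ideal $\fa$ contains $I(\Omega(N))^2$, and it is defined from the algebra $kN$ alone. Our partial isomorphism therefore induces a graded isomorphism
\[
T:R_k(H)\longrightarrow R_k(G).
\]
Indeed, it is bijective in the identity degree, and each other degree is spanned over that one by a unit. In particular, $T$ maps $\tC_k$ onto $C_k$.

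\subsection{The commutator subgroup}

\begin{pro}\label{pro:rational}
We have $T(\tC)=C$.
\end{pro}

\begin{proof}
By comparison of dimensions, it suffices to show that $T$ sends each commutator of two elements of $\tN$ into $C$.

Work in $kN_1$, where $N_1=N/(N'\cap N^p)$. The commutator subgroup of $N_1$ is central, and we identify it with $C$. Put $V=N/N'$ and $J=J(N_1)$. Then
\[
J/J^2=C\otimes kV,\qquad J^2/J^3=\operatorname{Sym}^2C\otimes kV.
\]
Write $\bar v$ for the image of $v\in V$ in $\overline V=V/V^p$, and let $\omega:\Lambda^2\overline V\to C$ be the commutator map. The algebra $\Lambda^*\overline V\otimes kV$ carries the de Rham differential, with $dv=\bar v\otimes v$. Checking on group elements shows that $xy-yx\equiv\omega(dx\wedge dy)$ modulo $J^2$ for all $x,y\in kN_1$. On the right we use their images in $kV$.

Now let $x$ and $y$ be the images under $\psi$ of two elements of $\tN$. Write
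\[
\dlog x\wedge\dlog y=\sum_{v\in V}\mu_v\otimes v,\qquad f_v=\omega(\mu_v)\in C_k.
\]
Then $[x,y]-1\equiv\sum_vf_v\otimes v$ modulo $J^2$. The element that we must place in $C$ is $\sum_vf_v$.

We claim that $f_v=0$ when $\bar v\neq0$. Since $\gamma_3(\tN)\leq(\tN')^p\subseteq1+J(\tN)^3$, the element $[x,y]$ is central modulo $J^3$. Commuting it with a lift of $v'\in V$ gives
\[
f_v\cdot\omega(\bar v\wedge\bar v')=0\quad\text{in }\operatorname{Sym}^2C_k
\]
for every $v$. This proves the claim unless $\omega(\bar v\wedge-)$ is zero. In that case, use that $\dlog x\wedge\dlog y$ is closed. It gives $\bar v\wedge\mu_v=0$, so $\mu_v$ is divisible by $\bar v$, and again $f_v=0$.

Let $\sigma$ denote the Frobenius of $k$, acting on coefficients. We next show that
\begin{equation}\label{eq:cartier}
\sum_{v\in V^p}\mu_v=\sigma\Big(\sum_{v\in V}\mu_v\Big).
\end{equation}
A minimal generating set of $V$ presents $kV$ as a quotient of the local ring $O$ of $k[t_1^{\pm1},\dots,t_d^{\pm1}]$ at $(1,\dots,1)$. Lift $x$ and $y$ to units of $O$, and write the wedge of their logarithmic differentials as
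$\sum_{i<j}g_{ij}\dlog t_i\wedge\dlog t_j$.
The monomials with all exponents between $0$ and $p-1$ form a basis of $O$ over $O^p$. Let $g_{ij}^0$ be the coefficient of $1$ in $g_{ij}$.

On a closed form, the Cartier operator replaces $g_{ij}$ by $(g_{ij}^0)^{1/p}$, and it fixes products of logarithmic differentials; see \cite[Section 7]{Ka70}. Hence $g_{ij}^0=g_{ij}^p$. In $kV$, the element $g_{ij}^0$ becomes the part of $g_{ij}$ supported on $V^p$. Applying the augmentation proves \eqref{eq:cartier}.

Apply $\omega$ to \eqref{eq:cartier} and use the claim. We find that $\sum_vf_v$ is fixed by $\sigma$, so it lies in $C$.
\end{proof}

\subsection{The Cayley transform}

Let $\mathcal A$ be the algebraic group of graded automorphisms of $R_{\Fb}(G)$ that fix $C$ pointwise. It is defined over $\F$.

\begin{pro}\label{pro:cayley}
The order of $\pi_0(\mathcal A)$ is prime to $p$.
\end{pro}

\begin{proof}
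Put $K=\Fb$. By Lemma \ref{lem:baer}, we can identify $\mathcal A(K)$ with the group of automorphisms of $G_K$ that are linear on $L_K$ and induce the identity on $Q$ and on $C_K$. Every element of $\mathcal A(K)$ has finite order. So it suffices to show that each element $\beta$ of $p$-power order lies in the identity component.

Consider the group
\[
P=(G_K\times_QG_K)/\{(c,c):c\in C_K\}.
\]
The classes of the pairs $(x,-x)$ with $x\in L_K$ form a subgroup isomorphic to the \emph{additive} group of $L_K$. Indeed, $(x,-x)(y,-y)$ differs from $(x+y,-x-y)$ by the diagonal element with entries $\frac12[x,y]$. The diagonal copy of $G_K/C_K$ normalizes this subgroup, meets it trivially, and together with it generates $P$. Thus
\[
P=(L_K,+)\rtimes G_K/C_K ,
\]
where the action on $L_K$ is by conjugation, and is $K$-linear.

The restriction of $\beta$ to $L_K$ is unipotent. So $Y=(\beta-1)(\beta+1)^{-1}$ is a nilpotent endomorphism of $L_K$ that kills $C_K$. The graph $\{(\beta g,g)\}$ meets $L_K\times L_K$ in the pairs
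\begin{equation}\label{eq:graph}
(m+Ym,\;m-Ym)=(z*m,\;(-z)*m),\qquad z=Ym-\tfrac12[Ym,m],
\end{equation}
with $m\in L_K$. The graph also surjects onto $Q$. Its image in $P$ is therefore a complement to $(L_K,+)$. It corresponds to a cocycle $\gamma:G_K/C_K\to L_K$, whose value at $m\in L_K$ is the element $z$ of \eqref{eq:graph}.

For $t\in K$, the multiple $t\gamma$ is again a cocycle. It defines the subgroup
\[
S_t=\{(t\gamma(g)\cdot g,\;(-t\gamma(g))\cdot g):g\in G_K\}
\]
of $G_K\times_QG_K$. This subgroup surjects onto $Q$, and it meets $L_K\times L_K$ in the pairs $(m+tYm,m-tYm)$. Since $Y$ is nilpotent, both projections $S_t\to G_K$ are bijective. Hence $S_t$ is the graph of an element $\beta_t\in\mathcal A(K)$.

On $L_K$ we have $\beta_t=(1+tY)(1-tY)^{-1}$. On a fixed set of coset representatives, $\beta_t$ is given by
$\beta_t(g)=\beta_t(t\gamma(g))\cdot t\gamma(g)\cdot g$.
These formulas are polynomial in $t$. So $t\mapsto\beta_t$ is a morphism from the affine line to $\mathcal A$, with $\beta_0=1$ and $\beta_1=\beta$.
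\end{proof}

\section{The invariance of $G/G^p$}

\begin{thm}\label{thm:main}
Let $p$ be an odd prime, and let $G$ and $H$ be finite $p$-groups with $\F G\cong\F H$. Then $G/G^p\cong H/H^p$.
\end{thm}

\begin{proof}
Dividing by normal subgroups contained in $G^p$ and $H^p$ does not change the two quotients in the statement. We may therefore pass to the groups and the partial isomorphism of Proposition \ref{pro:terminal}.

Let $\mathcal X$ be the variety of graded isomorphisms $R_{\Fb}(H)\to R_{\Fb}(G)$ that agree with $T$ on $\tC$. Proposition \ref{pro:rational} shows that $\mathcal X$ is defined over $\F$. It is a torsor under $\mathcal A$, and it contains the $k$-point $T$. By Proposition \ref{pro:cayley} and Lemma \ref{lem:torsor}(2), it has an $\F$-point.

Such a point identifies the groups of homogeneous units of augmentation $1$ in $R_{\F}(H)$ and $R_{\F}(G)$. By Lemma \ref{lem:baer}, this is an isomorphism $H/\tN^p\cong G/N^p$. Taking the largest quotient of exponent $p$ on each side gives $H/H^p\cong G/G^p$.
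\end{proof}

\begin{cor}
For odd $p$, the algebra $\F G$ determines the order of $G^p$. If $G$ has exponent $p$, then $\F G$ determines $G$.
\end{cor}

\begin{proof}
The order of $G$ is the dimension of $\F G$, so both assertions follow from Theorem \ref{thm:main}.
\end{proof}

\end{document}
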